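# The volume ratio of any two convex bodies is at most $C\sqrt n\,(\log\log n)^9$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\operatorname{vr}(K,L)\le C\sqrt n\,(\log\log n)^9$ for all convex bodies $K,L\subset\mathbb R^n$. The best previous bound was $C\sqrt{n\log n}$, and the order $\sqrt n$ cannot be improved. The main step is a structure theorem for symmetric convex bodies. In a suitable position, on a subspace of almost full dimension and up to a power of $\log\log n$, such a body contains the intersection of a ball of radius $\sqrt{\log n}$ with a family of slabs whose complements have Gaussian measures summing to $O(n)$.

## 1. Introduction

The volume ratio of two convex bodies $K,L\subset\mathbb R^n$ is
$$\operatorname{vr}(K,L)=\inf\big\{(|K|/|T(L)|)^{1/n}:\ T\text{ affine and invertible},\ T(L)\subset K\big\}.$$
Throughout, $n\ge16$, and $c,C,C_1,\dots$ denote positive absolute constants.

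Giannopoulos and Hartzoulaki [GH] proved in 2002 that $\operatorname{vr}(K,L)\le C\sqrt n\log n$. Galicer, Merzbacher and Pinasco [GMP2] recently improved this to $C\sqrt{n\log n}$, using work of Bizeul–Klartag and of Letwin. For every $K$ there is an $L$ with $\operatorname{vr}(K,L)\ge c\sqrt n$ [GMP1]. Whether $C\sqrt n$ is always an upper bound is asked in [GMP2] and in the survey [S, Problem 39].

Both upper bounds use a typical random rotation. As observed in [GMP2], this loses a factor $\sqrt{\log n}$ already for the cube and the cross-polytope. We show that no positive power of $\log n$ is needed.

**Theorem 1.** *For all convex bodies $K,L\subset\mathbb R^n$,*
$$\operatorname{vr}(K,L)\le C\sqrt n\,(\log\log n)^9 .$$
*Moreover, if $K$ and $L$ are origin-symmetric, then*
$$\big|\{T\in\mathbb R^{n\times n}:TL\subset K\}\big|^{1/n^2}\ \ge\ \frac{c}{n(\log\log n)^9}\Big(\frac{|K|}{|L|}\Big)^{1/n}.$$

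Both estimates are optimal up to the power of $\log\log n$. For the second, take $K=B_\infty^n$ and $L=B_1^n$. We do not remove the iterated logarithm, so the bound $C\sqrt n$ itself remains open.

The main new ingredient is the following theorem, whose model case is the cube with its $n$ defining slabs.

**Theorem 2.** *Let $K\subset\mathbb R^n$ be an origin-symmetric convex body of volume one. There are $T\in SL(n)$, a subspace $F$ of codimension at most $n/\log n$, and a finite set $V\subset F$ of vectors with $0<|v|\le1$, such that*
$$\sum_{v\in V}e^{-1/|v|^2}\le \frac n{\log n}\tag{1}$$
*and*
$$\big\{x\in F:\ |x|\le\sqrt{\log n},\ \ |\langle x,v\rangle|\le1\ \text{ for all }v\in V\big\}\subset C(\log\log n)^{9/2}\,TK .$$

To deduce Theorem 1, we condition a Gaussian matrix to respect these slabs. Chevet's inequality is then needed only for sets of radius about $1/\sqrt{\log n}$, where it loses no logarithm.

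Theorem 2 is proved in dual form: a random vector whose one-dimensional marginals are very rarely large lies, with positive probability, in a small multiple of the body. We split the law of the vector into pieces which satisfy a Poincaré inequality after slight smoothing. Under unit Gaussian noise, each piece is indistinguishable from its barycenter plus a subgaussian vector of low dimension. The barycenters satisfy the original hypothesis and lie in a smaller ball, which allows an induction on the radius.

Decomposing a measure at small entropy cost into concentrated pieces is an idea found, in other forms, in work of Austin [Au] and Eldan [E]. Polynomial approximation by iterating a Poincaré inequality is classical, and related expansions appear in the recent proofs of the KLS conjecture [BKL, BaK]. We do not use that conjecture.

## 2. Tools and the choice of position

We write $G,G'$ for independent standard Gaussian vectors in the Euclidean space at hand, and $\gamma$ for their law. We write $h_A$ for the support function of $A$, and $w(A)=\mathbb E h_A(G)$. The orthogonal projection onto $F$ is $P_F$, and $\mathsf N(A,B)$ is the least number of translates of $B$ covering $A$. Relative entropy is $D(\cdot\|\cdot)$, and $W_2$ is the quadratic Wasserstein distance. Tensors carry the Hilbert–Schmidt norm.

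We use the following results.

**(T1) Paouris–Pathak [PP].** Let $A\subset\mathbb R^n$ be a symmetric convex body and $a=(|A|/|B_2^n|)^{1/n}$. There is $T\in SL(n)$ such that $TA\subset Ca\sqrt n\,B_2^n$ and $w(TA\cap raB_2^n)\le Ca\sqrt{n\log(er^2)}$ for all $r\ge1$.

**(T2) Talagrand's subgaussian comparison, in van Handel's form [vH].** There is $c_0>0$ with the following property. If $X$ is centered and $\mathbb Ee^{\langle X,y\rangle}\le e^{c_0^2|y|^2}$ for all $y$, then $\mathbb E\phi(X)\le\mathbb E\phi(G)$ for every convex $\phi$. We may assume $c_0\le1/15$.

**(T3) Gaussian correlation [R].** For closed symmetric convex sets, $\gamma(A\cap B)\ge\gamma(A)\gamma(B)$.

**(T4) Chevet's inequality [AGM].** If $A,B\subset rB_2^n$ are compact and symmetric, and $\mathbf G$ is a standard Gaussian matrix, then $\mathbb E\sup_{x\in A,y\in B}\langle\mathbf Gx,y\rangle\le Cr(w(A)+w(B))$.

**(T5) Duality of entropy [AMS].** For every symmetric convex body $A$, we have $\mathsf N(B_2^n,CA^\circ)\le\mathsf N(A,B_2^n)^C$.

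We also use the Gaussian concentration, Poincaré, log-Sobolev and transportation inequalities, and the inequalities of Sudakov, Prékopa, Golden–Thompson and Blaschke–Santaló.

Call a symmetric convex body $A\subset\mathbb R^n$ **regular** if
$$A\subset B_2^n\quad\text{and}\quad w\Big(A\cap\frac r{\sqrt n}B_2^n\Big)\le\sqrt{\log(er)}\quad\text{for all }r\ge1 .$$
In particular, $w(A)\le\sqrt{\log(en)}$. Apply (T1) with $a=n^{-1/2}$ and shrink by a constant. This shows that **every symmetric convex body has a regular linear image $A$ with**
$$|A|^{1/n}\ge c/n,\qquad |A^\circ|^{1/n}\le C.\tag{2}$$
The second bound follows from the first by Blaschke–Santaló.

**Lemma 3.** *If $A$ is regular and $t\ge C$, then*

*(a) $\mathbb E\operatorname{dist}(G,tA^\circ)^2\le ne^{-ct^2}$;*

*(b) $\gamma(tA^\circ)\ge\exp(-ne^{-ct^2})$.*

*Proof.* (a) Choose $r$ with $\log(er)=t^2/4$. The support function of $A\cap rn^{-1/2}B_2^n$ is
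$$h(x)=\min_y\{h_A(x-y)+rn^{-1/2}|y|\}.$$
It is 1-Lipschitz and $\mathbb Eh(G)\le t/2$. So with probability at least $1-e^{-t^2/8}$ we have $h(G)\le t$, and then $\operatorname{dist}(G,tA^\circ)\le t\sqrt n/r$. On the complementary event, bound the distance by $|G|$ and use Cauchy–Schwarz with $\mathbb E|G|^4\le3n^2$.

(b) If $t\ge2\sqrt{\log(en)}$, concentration gives $\gamma(tA^\circ)\ge1-e^{-t^2/8}$, which suffices. Assume $t<2\sqrt{\log(en)}$.

Let $r\ge1$ and $u=r/\sqrt n$. The intersection of $A$ with a ball of radius $2u$ lies in a translate of $2(A\cap2uB_2^n)$. By Sudakov's inequality,
$$\log\mathsf N(A,uB_2^n)\le\log\mathsf N(A,2uB_2^n)+Cn\log(er)/r^2 .$$
Summing over $r,2r,4r,\dots$ gives $\log\mathsf N(A,uB_2^n)\le Cn/r$. By (T5), the ball $(\sqrt n/r)B_2^n$ is covered by $e^{Cn/r}$ translates of $CA^\circ$.

Take $r=e^{c't^2}$ with $c'$ small. Then $r\le en$. By (a) and Markov's inequality, the set $\frac t2A^\circ+(\sqrt n/r)B_2^n$ has Gaussian measure at least $1/2$. It is covered by $e^{Cn/r}$ translates of $tA^\circ$, each of measure at most $\gamma(tA^\circ)$. Hence $\gamma(tA^\circ)\ge\frac12e^{-Cn/r}\ge e^{-C'n/r}$, which gives (b). ∎

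### Parameters

Let $N$ be the least integer with $N\ge N_0$ and $2^N\ge\log n$. Thus $N\le C\log\log n$. Put
$$k=2^N,\qquad R=2N^2,\qquad\delta=k^{-4R},\qquad\tau=c_0/N,\qquad\varepsilon=\tau/3 .$$
Note that $\tau^2\le1/(100R)$. The absolute constant $N_0$ is chosen large enough that $4N\le\sqrt k$ and $200R\le k^2$, and that absolute constants can be absorbed into powers of $k$ below.

## 3. A flat convex potential

**Lemma 4.** *Let $A$ be regular. There are a subspace $F$ of codimension at most $n/k$ and an even convex function $f:F\to\mathbb R$ with 1-Lipschitz gradient, such that the function*
$$g(x)=\mathbb Ef(x+G)-\mathbb Ef(G),\qquad x\in F,$$
*has the following properties.*

*(i) $\mathbb Eg(\Gamma^{1/2}G)\le\delta\operatorname{tr}\Gamma$ for every symmetric operator $0\preceq\Gamma\preceq I$ on $F$.*

*(ii) If $g(x)\le1$, then $x\in CN^3A^\circ$.*

*Proof.* Put $\eta=\delta/(8k)$ and $b=\log(2/\eta)\le CN^3$. By Lemma 3(a), for $J=C_1(1+b)$ we have
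$$\mathbb E\operatorname{dist}(\sqrt{1+b}\,G,JA^\circ)^2\le\eta n .$$
Let $\phi=\frac12\operatorname{dist}(\cdot,JA^\circ)^2$. This function is even and convex, its gradient is 1-Lipschitz, and $x-\nabla\phi(x)\in JA^\circ$ for all $x$.

For $\Sigma\succeq0$ put $M(\Sigma)=\mathbb E\phi((I+\Sigma)^{1/2}G)$. Since $I+\Sigma\preceq(1+b)I+(\Sigma-bI)_+$, convexity gives
$$M(\Sigma)\le\mathbb E\phi\big(\sqrt{1+b}\,G+(\Sigma-bI)_+^{1/2}G'\big)\le\eta n+\operatorname{tr}(\Sigma-bI)_+\le\eta n+\tfrac\eta2\operatorname{tr}e^\Sigma .$$
Hence $M(\Sigma)-\eta\operatorname{tr}e^\Sigma$ attains its maximum over $\Sigma\succeq0$. Fix a maximizer $\Sigma$. Comparison with the zero matrix gives $\operatorname{tr}e^\Sigma\le4n$.

Let $F$ be spanned by the eigenvectors of $e^\Sigma$ with eigenvalue at most $4k$. Its codimension is at most $n/k$. With $G$ standard in $\mathbb R^n$, set
$$f(x)=\mathbb E\phi\big(x+(I+\Sigma-P_F)^{1/2}G\big),\qquad x\in F.$$
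Then $g$ is the restriction to $F$ of
$$\tilde g(x)=\mathbb E\phi\big(x+(I+\Sigma)^{1/2}G\big)-M(\Sigma).$$

Let $\Gamma$ be as in (i), extended by zero on $F^\perp$. By maximality and Golden–Thompson,
$$\mathbb Eg(\Gamma^{1/2}G)=M(\Sigma+\Gamma)-M(\Sigma)\le\eta\operatorname{tr}\big(e^\Sigma(e^\Gamma-I)\big)\le2\eta\operatorname{tr}(e^\Sigma\Gamma)\le\delta\operatorname{tr}\Gamma .$$

The function $\tilde g$ is nonnegative with 1-Lipschitz gradient, so $|\nabla\tilde g|^2\le2\tilde g$. Also $x-\nabla\tilde g(x)\in JA^\circ$. Since $B_2^n\subset A^\circ$, the inequality $g(x)\le1$ implies $x\in(J+2)A^\circ$. ∎

In Sections 4–6 we fix $A,F,f,g$ and work in $F$. The function $g$ is smooth, even, convex and nonnegative, and $g(0)=0$. We record two consequences of (i).

Take $\Gamma=\frac\pi2\,x\otimes x$. Evenness and Jensen's inequality give
$$g(x)\le2\delta|x|^2\qquad(|x|\le1/2).\tag{3}$$
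Thus $\mathbb E\nabla^2f(G)=\nabla^2g(0)\preceq4\delta I$. Now $\nabla f$ is odd, and $0\preceq\nabla^2f\preceq I$ almost everywhere. So for every unit vector $\theta$, the Gaussian Poincaré inequality gives
$$\mathbb E(\partial_\theta f(G))^2\le\mathbb E|\nabla^2f(G)\theta|^2\le\mathbb E\langle\nabla^2f(G)\theta,\theta\rangle\le4\delta.\tag{4}$$

## 4. Three lemmas on measures

The first lemma extracts a well-concentrated piece from an arbitrary measure.

**Lemma 5.** *Let $\rho$ be a finitely supported probability measure on $\{|z|^2\le s\}$. There is a probability measure $\pi\ll\rho$ with $D(\pi\|\rho)\le2s/\tau^2$ such that $Z\sim\pi$ has the following properties.*

*(a) $\mathbb Ee^{\langle Z-\mathbb EZ,y\rangle}\le e^{\tau^2|y|^2}$ for all $y$.*

*(b) The vector $X=Z+\tau G$ satisfies the Poincaré inequality with constant $2\tau^2$. That is, $\operatorname{Var}\phi(X)\le2\tau^2\,\mathbb E|\nabla\phi(X)|^2$ for every smooth $\phi$ whose gradient has polynomial growth.*

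*Proof.* Let $\gamma_\tau$ be the law of $\tau G$, and let $m_\pi$ be the barycenter of $\pi$. On the simplex of probability measures $\pi\ll\rho$, maximize the continuous function
$$\Phi(\pi)=D(\pi*\gamma_\tau\|\gamma_\tau)+\frac{|m_\pi|^2}{8\tau^2}-\frac12D(\pi\|\rho).$$
By convexity, the first term is at most $s/(2\tau^2)$. Since $\Phi(\rho)\ge0$, a maximizer $\pi$ satisfies $D(\pi\|\rho)\le2s/\tau^2$.

For $\pi'\ll\pi$, expanding each term about $\pi$ gives the identity
$$\Phi(\pi')-\Phi(\pi)=\mathcal L(\pi'-\pi)+D(\pi'*\gamma_\tau\|\pi*\gamma_\tau)+\frac{|m_{\pi'}-m_\pi|^2}{8\tau^2}-\frac12D(\pi'\|\pi),$$
where $\mathcal L$ is linear. The last three terms are of second order in $\pi'-\pi$, and $\pi$ lies in the relative interior of the face $\{\pi'\ll\pi\}$. Maximality therefore forces the linear term to vanish. Hence
$$D(\pi'*\gamma_\tau\|\pi*\gamma_\tau)+\frac{|m_{\pi'}-m_\pi|^2}{8\tau^2}\le\frac12D(\pi'\|\pi)\qquad\text{for all }\pi'\ll\pi.\tag{5}$$

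The Gibbs variational formula and (5) give (a):
$$\log\mathbb Ee^{\langle Z-m_\pi,y\rangle}=\sup_{\pi'}\big\{\langle m_{\pi'}-m_\pi,y\rangle-D(\pi'\|\pi)\big\}\le\sup_{a\ge0}\Big\{a|y|-\frac{a^2}{4\tau^2}\Big\}=\tau^2|y|^2 .$$

Next take $\pi'=(1+tu)\pi$ in (5), where $\mathbb Eu(Z)=0$, and let $t\to0$. This yields
$$\mathbb E\big(\mathbb E[u(Z)\mid X]\big)^2\le\tfrac12\mathbb Eu(Z)^2 .$$
Passing to the adjoint operator on mean-zero functions gives $\operatorname{Var}\mathbb E[\phi(X)\mid Z]\le\frac12\operatorname{Var}\phi(X)$. By the law of total variance and the Gaussian Poincaré inequality,
$$\operatorname{Var}\phi(X)\le2\,\mathbb E\operatorname{Var}(\phi(X)\mid Z)\le2\tau^2\,\mathbb E|\nabla\phi(X)|^2 .\qquad∎$$

The second lemma shows that, under unit noise, such a piece is visible only in a subspace whose dimension depends on $k$ alone. The very small error is what makes the later induction possible.

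**Lemma 6.** *Let $\zeta$ be a centered, finitely supported random vector with $|\zeta|^2\le k$. Suppose that, for some $0<\sigma\le\tau$, the vector $X=\zeta+\sigma G$ satisfies the Poincaré inequality with constant $2\sigma^2$. Then there is a subspace $H$ with $\dim H\le k^{3R+1}$ such that*
$$W_2(\zeta+G,\ P_H\zeta+G)\le2\sqrt k\,5^{-R}.$$

*Proof.* Let $H$ be spanned by the eigenvectors of $\operatorname{Cov}\zeta$ with eigenvalue greater than $k^{-3R}$. Then $\dim H\le k^{3R+1}$. Put $\Pi=I-P_H$, and let $Y=X+\sqrt{1-\sigma^2}\,G'$, which has the law of $\zeta+G$. Define
$$\phi(y)=\mathbb E[\Pi\zeta\mid Y=y],\qquad a^2=\mathbb E|\phi(Y)|^2 .$$

The logarithmic gradient of the density of $Y$ with respect to $\gamma$ is $\mathbb E[\zeta\mid Y=y]$. So $a^2$ is the average Fisher information, relative to the Gaussian measure on $H^\perp$, of the conditional law of $\Pi Y$ given $P_HY$. Apply the Gaussian log-Sobolev and transportation inequalities to these conditional laws. This gives
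$$W_2(\zeta+G,P_H\zeta+G)\le a .$$
It remains to bound $a$.

Let $h(x)=\mathbb E\phi(x+\sqrt{1-\sigma^2}\,G')$. Since $\phi$ is bounded, all derivatives of $h$ are bounded. Parseval's identity for Hermite expansions reads
$$\sum_{r\ge0}\frac{(1-\sigma^2)^r}{r!}|\nabla^rh(x)|^2=\mathbb E\big|\phi(x+\sqrt{1-\sigma^2}\,G')\big|^2 .$$
Consequently,
$$\mathbb E|\nabla^rh(X)|^2\le M^2\quad(0\le r\le R),\qquad\text{where } M=(2R)^{R/2}a.\tag{6}$$

Let $p$ be the vector-valued polynomial of degree less than $R$ such that $\mathbb E\nabla^rp(X)=\mathbb E\nabla^rh(X)$ for all $r<R$. It exists because these equations are triangular in its coefficients. Applying the Poincaré inequality $R$ times, coordinate by coordinate, gives
$$\mathbb E|h(X)-p(X)|^2\le(2\sigma^2)^R\,\mathbb E|\nabla^Rh(X)|^2\le(4\sigma^2R)^Ra^2\le25^{-R}a^2 .$$
Set $q(x)=\mathbb Ep(x+\sigma G)$. Then
$$a^2=\mathbb E\langle\Pi\zeta,\phi(Y)\rangle=\mathbb E\langle\Pi\zeta,h(X)\rangle\le\sqrt k\,5^{-R}a+\mathbb E\langle\Pi\zeta,q(\zeta)\rangle.\tag{7}$$

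Let $b_r=\nabla^rq(0)$, so that $b_r=0$ for $r\ge R$. For $r<R$ we have $\mathbb E\nabla^rq(\zeta)=\mathbb E\nabla^rh(X)$. Taylor's formula and (6) therefore give
$$|b_r|\le M+\sum_{j\ge1}|b_{r+j}|\frac{k^{j/2}}{j!}.$$
Since $3(e^{1/2}-1)<2$, downward induction yields $|b_r|\le3M(2\sqrt k)^{R-r}$.

By the choice of $H$, every real random variable $\xi$ satisfies $|\mathbb E[\xi\,\Pi\zeta]|^2\le k^{-3R}\,\mathbb E\xi^2$. Summing this over the coordinates $\xi$ of $\zeta^{\otimes r}$ gives $|\mathbb E[\Pi\zeta\otimes\zeta^{\otimes r}]|\le k^{(r-3R)/2}$. Hence
$$\mathbb E\langle\Pi\zeta,q(\zeta)\rangle\le\sum_{r<R}\frac{|b_r|}{r!}k^{(r-3R)/2}\le5\Big(\frac{8R}{k^2}\Big)^{R/2}a\le\sqrt k\,5^{-R}a .$$
Together with (7), this proves $a\le2\sqrt k\,5^{-R}$. ∎

The third lemma treats measures that give little mass to every half-space away from the origin.

**Lemma 7.** *Let $1\le s\le k$, and let $\nu$ be a finitely supported measure of mass at most one on $\{|u|^2\le s\}$. Suppose that*
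$$\nu\{u:\langle u,\theta\rangle\ge s^{-1/2}\}\le e^{-s}/n\qquad\text{for every unit vector }\theta .$$
*Then $\int g\,d\nu\le Ck^2\sqrt\delta$.*

*Proof.* Add an atom at $0$ to make $\nu$ a probability measure. Let $U,U'$ be independent with law $\nu$, and put $S=\mathbb E\,U\otimes U$. Then $\operatorname{tr}S\le s$.

Let $m=\lceil\log_2(sn)\rceil\le Ck$ and $\lambda_j=s2^{-j}$. For $0\le j<m$, let $P_j$ be the spectral projection of $S$ for the interval $(\lambda_{j+1},\lambda_j]$. Let $P_m$ be the spectral projection for $[0,\lambda_m]$. The rank $d_j$ of $P_j$ satisfies $d_j\le n$ and $d_j\lambda_j\le2s$. Telescoping gives
$$g(U)=\sum_{j=0}^m\int_0^1\langle\nabla g(Q_{j,t}U),P_jU\rangle\,dt,\qquad Q_{j,t}=tP_j+\sum_{i>j}P_i .$$

Fix $j$ and $t$, and write $P=P_j$ and $Q=Q_{j,t}$. Since $\nabla f$ is odd,
$$\nabla g(x)=\mathbb E[\nabla f(G)\,\chi_x(G)],\qquad\text{where }\chi_x(G)=e^{-|x|^2/2}\sinh\langle x,G\rangle .$$
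Also $\mathbb E\chi_x(G)\chi_y(G)=\sinh\langle x,y\rangle$. By Cauchy–Schwarz in $L^2(\gamma)$ and (4),
$$\big(\mathbb E\langle\nabla g(QU),PU\rangle\big)^2\le4\delta d_j\ \mathbb E\big[\langle PU,PU'\rangle\sinh\langle QU,QU'\rangle\big].\tag{8}$$

We split the last expectation into two parts. Both $\langle PU,PU'\rangle$ and $\langle QU,QU'\rangle$ have second moment at most $s\lambda_j$. Since $|\sinh x|\le2|x|$ on $[-1,1]$, the event $|\langle QU,QU'\rangle|\le1$ contributes at most $2s\lambda_j$.

On the complementary event, $|\langle U,Q^2U'\rangle|>1$, while $|Q^2U'|\le\sqrt s$. By hypothesis this event has probability at most $2e^{-s}/n$. The integrand is at most $se^s/2$, so it contributes at most $s/n$.

The right side of (8) is therefore at most $4\delta d_j(2s\lambda_j+s/n)\le20\delta s^2$. Taking square roots, integrating in $t$ and summing over $j$ proves the lemma. ∎

## 5. Induction on the radius

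Let $\psi(t)=(e^{t^2/\varepsilon^2}-e)_+$, an even convex function. Call a finitely supported measure $\rho$ on $F$ **light** if its mass is at most one and
$$\int\psi(\langle z,\theta\rangle)\,d\rho(z)\le\frac1n\qquad\text{for every unit vector }\theta .$$

**Proposition 8.** *If $\rho$ is light and supported in $\{|z|^2\le k\}$, then $\int g(z/8)\,d\rho(z)<1$.*

*Proof.* For $0\le j\le N$, put $\beta_j=\frac12(1-1/N)^j\in[\frac18,\frac12]$ and
$$a_j=\sup\Big\{\int g(\beta_jz)\,d\rho(z):\ \rho\text{ light and supported in }\{|z|^2\le2^j\}\Big\}.$$
By (3), $a_0\le\delta\le5^{-R}$. We shall prove
$$a_j\le k^2\big(a_{j-1}+4\cdot5^{-R}\big)\qquad(1\le j\le N).\tag{9}$$
This implies $a_j+8\cdot5^{-R}\le k^2(a_{j-1}+8\cdot5^{-R})$. Hence
$$a_N\le9k^{2N}5^{-R}=9(4/25)^{N^2}<1 .$$
Since $g(z/8)\le g(\beta_Nz)$, the proposition follows.

To prove (9), fix $j\ge1$, write $s=2^j$ and $\beta=\beta_j$, and let $\rho$ be light and supported in $\{|z|^2\le s\}$.

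*Step 1: decomposing $\rho$.* Define
$$u(z)=\sqrt s\,\frac{\nabla g(\beta z)}{|\nabla g(\beta z)|},$$
with $u(z)=0$ where the gradient vanishes. For a unit vector $\theta$, let
$$S_\theta=\{z:\langle u(z),\theta\rangle\ge s^{-1/2}\}.$$
For $|z|^2\le s$, convexity gives $g(u(z))\ge g(\beta z)+\langle\nabla g(\beta z),u(z)-\beta z\rangle$, and so
$$g(\beta z)\le g(u(z)).\tag{10}$$
If in addition $z\in S_\theta$, then
$$g(\beta z)\le\langle\nabla g(\beta z),\beta z\rangle\le\sqrt s\,|\nabla g(\beta z)|\le k^{3/2}\,\partial_\theta g(\beta z).\tag{11}$$

Start with the residual measure $\rho_*=\rho$. As long as some $\theta$ satisfies $\rho_*(S_\theta)>e^{-s}/n$, do the following.

1. Let $\rho'$ be the normalized restriction of $\rho_*$ to $S_\theta$. Note that $\rho'\le ne^s\rho$.
2. Apply Lemma 5 to $\rho'$ to obtain $\pi$.
3. Subtract from $\rho_*$ the largest multiple of $\pi$ that leaves it nonnegative.

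Each round removes a point from the support of $\rho_*$, so the procedure stops. It gives
$$\rho=\rho_*+\sum_ip_i\pi_i,\qquad p_i>0,\quad\sum_ip_i\le1 .$$
Each $\pi_i$ is supported in some $S_{\theta_i}$, and $\rho_*(S_\theta)\le e^{-s}/n$ for every $\theta$. Apply Lemma 7 to the image of $\rho_*$ under $u$. With (10), this gives
$$\int g(\beta z)\,d\rho_*\le Ck^2\sqrt\delta\le k^25^{-R}.\tag{12}$$

*Step 2: the barycenters.* Let $m_i$ be the barycenter of $\pi_i$, and let $\rho_i'$ be the measure from which $\pi_i$ was extracted. For any unit vector $\theta$, Jensen's inequality, the Gibbs variational formula and lightness give
$$\frac{\langle m_i,\theta\rangle^2}{\varepsilon^2}\le D(\pi_i\|\rho_i')+\log\int e^{\langle z,\theta\rangle^2/\varepsilon^2}d\rho_i'\le\frac{2s}{\tau^2}+\log(e+e^s)\le\frac{3s}{\tau^2}.$$
Since $\varepsilon=\tau/3$, we get $|m_i|^2\le s/2$. The measure with mass $p_i$ at each $m_i$ is light, by convexity of $\psi$. Therefore
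$$\sum_ip_i\,g(\beta_{j-1}m_i)\le a_{j-1}.\tag{13}$$

*Step 3: replacing a piece by its barycenter.* Fix $i$. Let $Z\sim\pi_i$ and $\zeta=\beta(Z-m_i)$, so that $|\zeta|^2\le k$. By Lemma 5(b), Lemma 6 applies to $\zeta$ with $\sigma=\beta\tau$. Let $H$ be the resulting subspace, and put $Y=\beta m_i+P_H\zeta$.

We have $\partial_{\theta_i}g(x)=\mathbb E\,\partial_{\theta_i}f(x+G)$, and $\partial_{\theta_i}f$ is 1-Lipschitz. Hence
$$\mathbb E\,\partial_{\theta_i}g(\beta Z)\le\mathbb E\,\partial_{\theta_i}g(Y)+2\sqrt k\,5^{-R}.\tag{14}$$
Since $g$ is convex and nonnegative, $\partial_{\theta_i}g(Y)\le4N\,g\big(Y+\frac{\theta_i}{4N}\big)$. The argument of $g$ is a convex combination:
$$Y+\frac{\theta_i}{4N}=\Big(1-\frac1N\Big)\beta_{j-1}m_i+\frac1{2N}\big(2NP_H\zeta\big)+\frac1{2N}\cdot\frac{\theta_i}2 .$$

By Lemma 5(a) and $2N\beta\tau\le c_0$, the vector $2NP_H\zeta$ satisfies the hypothesis of (T2) in $H$. With Lemma 4(i), we obtain
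$$\mathbb Eg(2NP_H\zeta)\le\mathbb Eg(P_HG)\le\delta\dim H\le k^{1-R}.$$
Also $g(\theta_i/2)\le\delta$ by (3). Since $4N\le\sqrt k$, it follows that
$$\mathbb E\,\partial_{\theta_i}g(Y)\le\sqrt k\,\big(g(\beta_{j-1}m_i)+5^{-R}\big).$$
Combining this with (11) and (14) gives
$$\int g(\beta z)\,d\pi_i\le k^2\big(g(\beta_{j-1}m_i)+3\cdot5^{-R}\big).$$
Multiply by $p_i$, sum over $i$, and use (12) and (13). This proves (9). ∎

## 6. Proof of Theorem 2

By duality, Proposition 8 gives a fractional cover by complements of slabs. The next lemma turns this into a finite cover. Its proof combines the standard double-sampling argument of Vapnik and Chervonenkis with Novikoff's perceptron argument.

**Lemma 9.** *Let $\mu$ be a probability measure on the unit sphere, let $0<p\le1$, and let $L\ge1$ be an integer. There is a set $\Theta$ of at most $C(L/p)\log(2L/p)$ unit vectors with the following property. If $|z|^2\le L$ and $\mu\{\theta:|\langle z,\theta\rangle|\ge2\}\ge p$, then $|\langle z,\theta\rangle|>1$ for some $\theta\in\Theta$.*

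*Proof.* Let $M\ge8/p$ be an integer, and suppose that no set of at most $M$ vectors works. Sample $\theta_1,\dots,\theta_M,\theta_1',\dots,\theta_M'$ independently from $\mu$. By Chebyshev's inequality for the second sample, the following event has probability at least $1/2$: there is $z$ with $|z|^2\le L$ such that $|\langle z,\theta_i\rangle|\le1$ for all $i$, and $|\langle z,\theta_i'\rangle|\ge2$ for at least $pM/2$ indices $i$.

Given such a $z$, start from $z'=0$. Whenever one of the $2M$ sample points $\theta$ satisfies $|\langle z-z',\theta\rangle|\ge1/2$, add $\pm\theta/2$ to $z'$ so that $|z-z'|^2$ decreases by at least $1/4$. This stops after at most $4L$ steps. At that point,
$$|\langle z',\theta_i\rangle|<\tfrac32\ \text{ for all }i,\qquad|\langle z',\theta_i'\rangle|>\tfrac32\ \text{ for at least }pM/2\text{ indices }i.\tag{15}$$

The vector $z'$ belongs to a list of at most $(4M+1)^{4L}$ vectors determined by the unordered sample. Now swap each pair $\theta_i,\theta_i'$ independently with probability $1/2$. This preserves the list and the law of the sample. For a fixed $z'$, the probability over the swaps that (15) holds is at most $2^{-pM/2}$. Hence
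$$\tfrac12\le(4M+1)^{4L}2^{-pM/2}.$$
This is false for $M=\lceil C(L/p)\log(2L/p)\rceil$ with $C$ large. ∎

**Proposition 10.** *Let $A$ be regular and put $\Lambda=C(\log\log n)^{9/2}$. There are a subspace $F$ of codimension at most $n/\log n$ and a finite set $V\subset(F\cap B_2^n)\setminus\{0\}$ satisfying (1), such that*
$$\{x\in F:|x|\le\sqrt{\log n},\ |\langle x,v\rangle|\le1\text{ for all }v\in V\}\subset\Lambda A^\circ.\tag{16}$$
*Consequently, with $\hat V=\operatorname{conv}(V\cup-V\cup\{0\})$,*
$$P_FA\subset\Lambda\hat V+\frac\Lambda{\sqrt{\log n}}B_2^n.\tag{17}$$

*Proof.* Take $F$ and $g$ from Lemma 4, and consider the compact set
$$\Omega=\{z\in F:|z|^2\le k,\ g(z/8)\ge1\}.$$
If $\Omega$ is empty, Lemma 4(ii) gives (16) with $V=\emptyset$. Assume it is not.

By Proposition 8, no finitely supported probability measure on $\Omega$ is light. Such measures are weakly dense among all probability measures on $\Omega$. The minimax theorem therefore gives a probability measure $\mu$ on the unit sphere of $F$ with
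$$\int\psi(\langle z,\theta\rangle)\,d\mu(\theta)\ge\frac1n\qquad\text{for all }z\in\Omega .$$

We have $\psi(t)\le\sum_{j\ge1}e^{j+1}\mathbf 1_{\{|t|\ge\varepsilon\sqrt j\}}$ and $\sum_{j\ge1}e^{1-j}<2$. So for each $z\in\Omega$ there is an integer $1\le j\le k/\varepsilon^2$ such that
$$\mu\{\theta:|\langle z,\theta\rangle|\ge\varepsilon\sqrt j\}\ge p_j:=\frac{e^{-2j}}{2n}.$$
For each $j$ in this range, apply Lemma 9 with $p=p_j$ and $L=k^2\ge4k/\varepsilon^2$ to the vectors $2z/(\varepsilon\sqrt j)$. Since $\log n\le k$, the resulting set $\Theta_j$ satisfies
$$|\Theta_j|\le Cnk^2e^{2j}(k+j)\le nk^4e^{3j}.$$
Every $z\in\Omega$ satisfies $|\langle z,\theta\rangle|>\varepsilon\sqrt j/2$ for some $j$ and some $\theta\in\Theta_j$.

Let $V=\bigcup_j(4j+5N)^{-1/2}\Theta_j$. Then
$$\sum_{v\in V}e^{-1/|v|^2}\le nk^4e^{-5N}\sum_{j\ge1}e^{-j}\le\frac nk,$$
which proves (1).

Let $x$ belong to the left side of (16), and put $z=\varepsilon x/(6\sqrt N)$. Then $|z|^2\le k$. Since $4j+5N\le9Nj$, we also have $|\langle z,\theta\rangle|\le\varepsilon\sqrt j/2$ for all $j$ and all $\theta\in\Theta_j$. Thus $z\notin\Omega$, so $g(z/8)<1$. Lemma 4(ii) gives $z\in CN^3A^\circ$, and hence $x\in CN^{9/2}A^\circ$. This proves (16). Taking polars in $F$ gives (17). ∎

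To obtain Theorem 2, let $A$ be a regular linear image of $K^\circ$ satisfying (2). Then $A^\circ=\lambda TK$ for some $T\in SL(n)$ and $0<\lambda\le C$, and (16) is the required inclusion. ∎

## 7. Proof of Theorem 1

As in [GH], it suffices to treat symmetric bodies. Indeed, some translate of $K$ satisfies $|K\cap(-K)|\ge2^{-n}|K|$, and the Rogers–Shephard inequality gives $|L-L|\le4^n|L|$. Replacing $K$ by $K\cap(-K)$ and $L$ by $L-L$ costs a factor of at most $8$.

Both assertions of the theorem are invariant under separate linear changes of $K$ and $L$. We may therefore assume that $A_1=L$ and $A_2=K^\circ$ are regular and satisfy (2). In particular,
$$(|K|/|L|)^{1/n}\le Cn.\tag{18}$$
Write $\ell=\log n$. For $i=1,2$, take $F_i$ and $V_i$ from Proposition 10, put $P_i=P_{F_i}$, and define
$$D_i=(P_iA_i+\Lambda\hat V_i)\cap\Lambda\ell^{-1/2}B_2^n .$$
By (17), $P_iA_i\subset\Lambda\hat V_i+D_i$.

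*Step 1: a large set of matrices of small norm.* Let $\mathcal E$ be the closed symmetric convex set of $n\times n$ matrices $T$ satisfying:

1. $h_{P_2A_2}(Tv)\le C_1$ for all $v\in V_1$;
2. $h_{P_1A_1}(T^*v')\le C_1$ for all $v'\in V_2$;
3. $|\langle Tv,v'\rangle|\le2$ for all $v\in V_1$ and $v'\in V_2$;
4. $\langle Tx,y\rangle\le C_2\Lambda^2$ for all $x\in D_1$ and $y\in D_2$.

We estimate the Gaussian measure of each constraint.

By Prékopa's inequality and symmetry, the Gaussian measure of $tA_2^\circ\cap F_2$ within $F_2$ is at least $\gamma(tA_2^\circ)$. Apply Lemma 3(b) with $t=C_1/|v|$ and $C_1$ large. The constraint in 1 for a single $v$ then has measure at least $\exp(-ne^{-1/|v|^2})$. By (1), the product of these measures is at least $e^{-n^2/\ell}$. The same holds for 2.

For 3, put $\alpha=|v|^{-2}\ge1$ and $\alpha'=|v'|^{-2}\ge1$. The constraint fails with probability at most $e^{-2\alpha\alpha'}\le e^{-\alpha-\alpha'}$, so its measure is at least $\exp(-2e^{-\alpha-\alpha'})$. The product over all pairs is at least $e^{-2n^2/\ell^2}$.

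For 4, condition (1) gives $\mathbb P(h_{\hat V_i}(G)>t)\le ne^{1-t^2/2}$ when $t^2\ge2$. So $w(\hat V_i)\le C\sqrt\ell$, and hence $w(D_i)\le C\Lambda\sqrt\ell$. The radius of $D_i$ is at most $\Lambda/\sqrt\ell$. By (T4) and Markov's inequality, constraint 4 has measure at least $1/2$ when $C_2$ is large.

The Gaussian correlation inequality now gives
$$\gamma(\mathcal E)\ge e^{-Cn^2/\ell}.\tag{19}$$

Let $T\in\mathcal E$, $x\in P_1A_1$ and $y\in P_2A_2$. Write $x=x'+x''$ with $x'\in\Lambda\hat V_1$ and $x''\in D_1$, and similarly $y=y'+y''$. Then
$$\langle Tx,y\rangle=\langle Tx',y\rangle+\langle Tx,y'\rangle-\langle Tx',y'\rangle+\langle Tx'',y''\rangle .$$
The four terms are bounded by the four constraints, respectively. Therefore
$$P_2TP_1(L)\subset C\Lambda^2K\qquad\text{for every }T\in\mathcal E.\tag{20}$$

*Step 2: a large determinant.* Let $d(T)$ be the Hilbert–Schmidt distance from $T$ to $\mathcal E$. It is convex and 1-Lipschitz, and it vanishes on $\mathcal E$. By Gaussian concentration and (19), $\mathbb Ed(\mathbf G)\le Cn/\sqrt\ell$.

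In the polar decomposition $\mathbf G=U(\mathbf G^*\mathbf G)^{1/2}$, the orthogonal factor $U$ is independent of the positive factor. The latter has mean $aI$, where $c\sqrt n\le a\le\sqrt n$. Jensen's inequality gives $\mathbb Ed(aU)\le\mathbb Ed(\mathbf G)$. So there are an orthogonal matrix $U$ and $T\in\mathcal E$ with
$$\|T-aU\|_{HS}\le Cn/\sqrt\ell .$$

Put $T'=P_2TP_1$. Since $\|U-P_2UP_1\|_{HS}\le2\sqrt{n/\ell}$, we also have $\|T'-aU\|_{HS}\le Cn/\sqrt\ell$. Suppose that exactly $m$ singular values of $T'$ are less than $a/2$. Then $ma^2/4\le\|T'-aU\|_{HS}^2$, so $m\le Cn/\ell$.

Write $T'=O(T'^*T')^{1/2}$ with $O$ orthogonal, and let $S=T'+O$. The singular values of $S$ are those of $T'$ increased by $1$. Hence
$$|\det S|\ge(a/2)^{n-m}\ge(a/2)^n\,n^{-m/2}\ge(c\sqrt n)^n .$$
Since $L\subset B_2^n\subset K$, (20) gives $S(L)\subset C\Lambda^2K$. With (18), we conclude that
$$\operatorname{vr}(K,L)\le\frac{C\Lambda^2}{|\det S|^{1/n}}\Big(\frac{|K|}{|L|}\Big)^{1/n}\le C\Lambda^2\sqrt n\le C\sqrt n\,(\log\log n)^9 .$$

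*Step 3: the volume of the operator ball.* The map $\mathcal P:T\mapsto P_2TP_1$ is an orthogonal projection on $\mathbb R^{n\times n}$. Its kernel has dimension $r\le2n^2/\ell$. Let $\mathcal B$ be the Hilbert–Schmidt unit ball of that kernel. By (20), every matrix in $\mathcal P\mathcal E+\mathcal B$ maps $L$ into $C\Lambda^2K$.

The volume of $\mathcal P\mathcal E$ in the range of $\mathcal P$ is at least its Gaussian measure there, and hence at least $\gamma(\mathcal E)$. The volume of $\mathcal B$ is at least $n^{-r}\ge e^{-2n^2}$. Thus
$$|\{T:TL\subset K\}|^{1/n^2}\ge c/\Lambda^2 .$$
Together with (18), this proves the second assertion of Theorem 1. ∎
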